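# Universal asymptotics of return probabilities on polycyclic-by-hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a non-amenable group the return probability of a symmetric random walk is an exponential term times a subexponential correction. For connected Lie groups the possible corrections were classified by Varopoulos. We give such a classification for all extensions of non-elementary hyperbolic groups by polycyclic groups, and for all symmetric finitely supported walks on them. Three types occur: polynomial, $\exp(-\Theta(n^{1/5}))$ and $\exp(-\Theta(n^{1/3}))$. The type is read off from the algebraic structure of the group. In particular, every such walk on $SL_2(\mathbb Z)\ltimes\mathbb Z^2$ is of the third type.

## 1. Introduction

The study of return probabilities on non-amenable groups goes back to Kesten [Ke]. Let $\mu$ be a symmetric probability measure whose finite support generates a group $\Gamma$, and put $p_n=\mu^{*n}(e)$. The spectral radius $\rho=\lim p_{2n}^{1/2n}$ is smaller than $1$ exactly when $\Gamma$ is non-amenable. The local limit problem asks for the size of the *correction*
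$$r_n=\rho^{-2n}p_{2n}.$$

The model case is simple random walk on the free group $F_2$, where
$$\sum_{n\ge0}p_nz^n=\frac{3}{1+\sqrt{4-3z^2}} .$$
The square root singularity gives $\rho=\sqrt3/2$ and $r_n\sim c\,n^{-3/2}$. The same exponent was found by Lalley [La] for finite range walks on free groups, by Gouëzel and Lalley [GL] for cocompact Fuchsian groups, and by Gouëzel [Go] for all non-elementary hyperbolic groups. Dussaule [Du] extended it to many walks on relatively hyperbolic groups.

For polycyclic groups there is a dichotomy, due to Varopoulos, Alexopoulos, and Hebisch and Saloff-Coste [VSC, Al, HS]. Here $\rho=1$, and $r_n$ is polynomial if the growth is polynomial and $\exp(-\Theta(n^{1/3}))$ otherwise. Varopoulos [Va] proved that this alternative holds for the correction on every connected Lie group, amenable or not, for measures with a continuous compactly supported density.

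Much less is known for discrete groups that have both a solvable and a non-amenable part. The comparison theorem of Pittet and Saloff-Coste [PS] loses exponential factors and so does not detect $r_n$. In fact Cartwright [Ca] showed that the order of $r_n$ can depend on $\mu$. The rapid decay property gives polynomial lower bounds [CPS], but it fails as soon as there is an amenable subgroup of exponential growth [Ch]. To our knowledge the order of $\log r_n$ was not known even for $SL_2(\mathbb Z)\ltimes\mathbb Z^2$.

We solve this problem for extensions of hyperbolic groups by polycyclic groups. Since measures cannot be compared, we work directly at the spectral radius of the given walk, using Gouëzel's estimates for the Green function of the quotient. The proof balances a cost $\exp(-n/L^2)$ against the number of elements of the kernel that can be produced along a typical geodesic of length $L$ in the quotient. This number is polynomial, $\exp\Theta(\sqrt L)$ or $\exp\Theta(L)$.

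## 2. Main results

Throughout,
$$1\to N\to\Gamma\to H\to1$$
is an exact sequence with $N$ polycyclic and $H$ non-elementary hyperbolic. The extension need not split.

The group $N$ either has exponential growth or is virtually nilpotent. We may replace $N$ by a characteristic subgroup of finite index, since a finite-by-hyperbolic group is hyperbolic. Thus we assume that $[N,N]$ is nilpotent, and in the virtually nilpotent case that $N$ is torsion-free nilpotent (see [Se]). In the latter case $H$ acts on $N/[N,N]$ modulo torsion. This defines the *monodromy*
$$\phi:H\to GL_d(\mathbb Z),\qquad Q=\phi(H).$$

**Theorem 1.** *Let $\mu$ be a symmetric probability measure whose finite support generates $\Gamma$. There are constants $c,C>0$ such that the following holds for all large $n$.*

(i) *If $N$ is nilpotent and $Q$ is virtually unipotent, then*
$$n^{-C}\le r_n\le Cn^{-3/2}.$$

(ii) *If $N$ is nilpotent and $Q$ is virtually solvable but not virtually unipotent, then*
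$$\exp(-Cn^{1/5})\le r_n\le\exp(-cn^{1/5}).$$

(iii) *If $N$ has exponential growth, or if $N$ is nilpotent and $Q$ is not virtually solvable, then*
$$\exp(-Cn^{1/3})\le r_n\le\exp(-cn^{1/3}).$$

The three cases are exhaustive. Hence the type of $r_n$ does not depend on $\mu$ and is unchanged on passing to a subgroup of finite index. If $H$ is elementary then $\Gamma$ is virtually polycyclic, so Theorem 1 and the classical dichotomy together cover all polycyclic-by-hyperbolic groups.

We do not determine the constants in the exponents, nor the exact power in case (i). For the latter we expect the following.

**Conjecture 1.** *In case (i) we have $r_n\sim c\,n^{-\alpha}$, where $\alpha\in\frac14\mathbb Z$ depends only on $\Gamma$.*

**Example 1.** For $A,B\in SL_2(\mathbb Z)$ let $\Gamma_{A,B}=\mathbb Z^2\rtimes F_2$, where the free generators act by $A$ and $B$. All three cases occur in this family.

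**Example 2.** The theorem applies to $SL_2(\mathbb Z)\ltimes\mathbb Z^2$, and to the fundamental group of every torus bundle over a closed negatively curved manifold. We return to both examples in Section 6.

## 3. The Green Function

We replace $\mu$ by $\mu*\mu$, and $\Gamma$ by the subgroup of index at most two that its support generates. This does not change the case in Theorem 1. From now on the operator $P\psi(\gamma)=\sum_s\mu(s)\psi(\gamma s)$ is positive semidefinite, and $r_n=\rho^{-n}p_n$ is non-increasing.

A bar denotes the image in $H$. We put $\Sigma=\operatorname{supp}\mu$ and give $H$ the word metric of $\bar\Sigma$, with spheres $\mathbb S_n$. For each $x\in H$ we fix a geodesic $x_0=e,\dots,x_{|x|}=x$, extended by $x_j=e$ for $j<0$ and $x_j=x$ for $j>|x|$. We choose an integer $\delta\ge1$ such that any geodesics from $e$ to $x$ and to $y$ are $\delta$-close at all times up to the Gromov product $(x|y)$. The constants $c,C>0$ never depend on $n$ or $L$.

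### 3.1. Basic estimates

As $N$ is amenable, $\bar\mu$ also has spectral radius $\rho$ [Ke]. Set
$$G(x)=\sum_{n\ge0}\rho^{-n}\bar\mu^{*n}(x),\qquad w(x)=G(x)^2 .$$
We call $w(X)=\sum_{x\in X}w(x)$ the *weight* of $X\subset H$. Concatenation of paths gives $w(xy)\ge c\,w(x)w(y)$. Also $w(x^{-1})=w(x)$, and $w(xg)\asymp w(x)$ for bounded $g$.

We use the following results of Gouëzel [Go, Theorems 1.1, 2.3, 2.9 and Lemmas 2.5, 2.4].

- **(G1)** $\bar\mu^{*n}(e)\sim c\rho^nn^{-3/2}$.
- **(G2)** If $|xy|\ge|x|+|y|-K$, then $w(xy)\le C_Kw(x)w(y)$.
- **(G3)** There is $\beta>0$ with the following property. If $s$ is a generator and $sy,sy'$ are geodesic words with a common prefix of length $k$, then $\log\frac{w(sy)}{w(y)}$ and $\log\frac{w(sy')}{w(y')}$ differ by at most $Ce^{-\beta k}$.
- **(G4)** $w(\mathbb S_n)\le C$. Thus an annulus of bounded width has bounded weight.
- **(G5)** For all $x,y$ there is $a$ with $|a|\le C$ and $|xay|\ge|x|+|y|$.

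By (G2) and (G4), for $0\le i\le j\le n$ and any function $F\ge0$,
$$\sum_{x\in\mathbb S_n}w(x)F(x_i^{-1}x_j)\le C\sum_{g\in\mathbb S_{j-i}}w(g)F(g).\tag{3.1}$$

**Lemma 1.** *We have $w(x)\le Ce^{-c|x|}$ and $w(\mathbb S_n)\ge c$. Moreover, for $z\in H$ and $L\ge1$,*
$$\sum_{|g|\le L}w(zg^{-1})w(g)\le CL\,w(z).\tag{3.2}$$

*Proof.* Positive definiteness gives $\bar\mu^{*n}(x)\le\bar\mu^{*n}(e)$. Hence $G(x)\le\sum_{n\ge|x|}\rho^{-n}\bar\mu^{*n}(e)$, which tends to $0$ by (G1). Cutting a geodesic into long pieces and applying (G2) gives exponential decay.

By (G2), $w(\mathbb S_{n+k})\le Cw(\mathbb S_n)w(\mathbb S_k)$. If $Cw(\mathbb S_n)<1$ for some $n\ge1$, then $w$ is summable. But $\sum_x w(x)=\sum_n(n+1)\rho^{-n}\bar\mu^{*n}(e)=\infty$ by (G1).

For (3.2) put $x=zg^{-1}$. Choose a point $v$ on the fixed geodesic to $z$ that is within bounded distance of all three sides of the triangle $e,x,z$. Then $d(v,z)\le L+C$, and (G2) gives
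$$w(x)\,w(x^{-1}z)\le C\,w(v)\,w(v^{-1}x)^2\,w(v^{-1}z)\le C\,w(z)\,w(v^{-1}x)^2 .$$
There are $O(L)$ choices of $v$, and $\sum w^2<\infty$ by (G4) and the exponential decay. ∎

### 3.2. Typical geodesics

The rest of this section proves the following statement.

**Proposition 1.**

(a) *Let $H_0$ be a normal subgroup of finite index in $H$, and let $\ell(x)$ be the word length of the image of $x$ in $H/[H_0,H_0]$. Then $\sum_{x\in\mathbb S_n}w(x)\ell(x)^8\le Cn^4$.*

(b) *If $Q$ is virtually solvable but not virtually unipotent, then $\{y\in\mathbb S_L:\|\phi(y)\|\ge ce^{\sqrt L}\}$ has weight at least $c$ for large $L$.*

(c) *If $Q$ is not virtually solvable, then $\{y\in\mathbb S_L:\|\phi(y)\|\ge e^{cL}\}$ has weight at least $c$ for large $L$.*

As in [GL, Go] we use Cannon's automaton [Cn]. This is a finite directed graph with edges labelled by generators. Its paths from an initial vertex $v_*$ spell geodesics and are in bijection with $H$. Given $H_0$, we take the product of the graph with $H/H_0$ and keep the reachable vertices. Then each vertex determines the coset of the paths from $v_*$ that end there.

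We also write $\omega$ for the element spelled by a path $\omega$. Every path is geodesic, and each element is spelled by boundedly many paths.

Fix a path $t_v$ from $v_*$ to each vertex $v$, with $t_{v_*}$ empty. For a homomorphism $h:H_0\to\mathbb R$ and a path $\omega$ from $v$ to $v'$ put $h[\omega]=h(t_v\omega t_{v'}^{-1})$. This is a sum over the edges of $\omega$. On loops at $v$ it equals the homomorphism $h^v(x)=h(t_vxt_v^{-1})$.

Let $\mathcal C$ be a strongly connected component with at least one edge. By (G3),
$$\theta(\omega)=\lim_{n\to\infty}\log\frac{w(\omega_1\cdots\omega_n)}{w(\omega_2\cdots\omega_n)}$$
is a Hölder function on the infinite paths in $\mathcal C$. By (G2) its $n$-th Birkhoff sum is $\log w(\omega_1\cdots\omega_n)+O(1)$. Let $\Pi(t)$ be the pressure of $\theta+th[\omega_1]$. We use the following standard facts [Bo, PP]; the periodic case follows by taking a power of the shift.

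- The function $\Pi$ is analytic. Uniformly for $|t|\le1$, the paths of length $n$ in $\mathcal C$ satisfy $\sum_\omega w(\omega)e^{th[\omega]}\le Ce^{n\Pi(t)}$.
- There is an ergodic stationary measure $m$ that gives each path $\omega$ of length $n$ a mass $\asymp w(\omega)e^{-n\Pi(0)}$. It satisfies $\Pi'(0)=\int h[\omega_1]\,dm$.
- Under $m$ the sums $h[\omega_1\cdots\omega_n]$ obey a central limit theorem. The variance vanishes only if $h[\omega]=|\omega|\Pi'(0)$ for every loop $\omega$.

By (G4), $\Pi(0)\le0$. We call $\mathcal C$ *maximal* if $\Pi(0)=0$. A maximal component exists, since otherwise $w(\mathbb S_n)$ would decay exponentially. In a maximal component the paths of any given length have total weight $\asymp1$.

Part (a) of the next lemma is in [Go, Section 3]. Parts (b) and (c) adapt arguments known for the counting measure [CF, GMM].

**Lemma 2.** *Let $\mathcal C$ be maximal and let $v$ be a vertex of $\mathcal C$.*

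(a) *No path leads from $\mathcal C$ to another maximal component.*

(b) *For every $p\ge1$, the loops at $v$ of length divisible by $p$ generate a subgroup $\Lambda$ of finite index in $H$.*

(c) *For every $h$ we have $\Pi'(0)=0$.*

*Proof.* Each time, the opposite assumption produces too much weight in an annulus.

(a) Suppose a path leads to the maximal component $\mathcal C'$. Join a path of length $k$ in $\mathcal C$ to a path of length $n-k$ in $\mathcal C'$ by a path of bounded length. For each $k$ the resulting paths have weight at least $c$. They leave $\mathcal C$ at time $k+O(1)$, so each arises boundedly often as $k$ varies. An annulus of bounded width thus has weight at least $cn$, contradicting (G4).

(b) We claim that, for a suitable $K$, every $g\in H$ equals $k_1\omega k_2$ with $|k_1|,|k_2|\le K$ and $\omega$ a path in $\mathcal C$.

Take paths $\xi,\eta$ in $\mathcal C$ of lengths $k$ and $n-k$. By (G5) there are bounded $a,a'$ such that $z=\xi aga'\eta$ has length at least $n+|g|$. The concatenated path stays at all times within a distance $K'$ of the geodesic to $z$, where $K'$ does not depend on $g$. So for fixed $k$ each $z$ arises boundedly often, and the set $Z_k$ of these elements has weight at least $c\,w(g)$.

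Suppose that $z\in Z_k\cap Z_{k'}$ with $k'\ge k+|g|+C$. Then $\xi a$ and $\xi ag$ are within $2K'$ of two prefixes of the path $\xi'$ of length $k'$. This gives the claim for $g$ with $K=2K'$. If the claim fails for $g$, we therefore get about $n/(|g|+C)$ disjoint sets $Z_k$ in one annulus. This is impossible for large $n$.

Every path in $\mathcal C$ extends, by bounded paths at both ends, to a loop at $v$ of length divisible by $p$. Thus $H$ is a finite union of sets $k_1\Lambda k_2$, which are cosets of conjugates of $\Lambda$. By Neumann's lemma [Ne], $\Lambda$ has finite index.

(c) Suppose that $\alpha=\Pi'(0)\ne0$. Apply the ergodic theorem and complete paths to loops at $v$. This gives sets $X_k\subset H_0$ of weight at least $c$ on which $|x|=k+O(1)$ and $h^v(x)=k\alpha+o(k)$.

Consider pairs $x\in X_k$, $y\in X_{n-k}$. If $|xy^{-1}|<|x|+|y|-2K$, then the geodesics to $x^{-1}$ and $y^{-1}$ are $\delta$-close at time $K$. By (3.1) and Lemma 1, such pairs contribute at most $Ce^{-cK}$ to $\sum w(x)w(y)$. Fix $K$ large and discard them.

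On the remaining pairs the map $(x,y)\mapsto xy^{-1}$ is boundedly many-to-one. Its image has weight at least $c$, lies in $\{z:|z|=n+O(1)\}$, and satisfies $h^v=(2k-n)\alpha+o(n)$. For $k=\lfloor in/J\rfloor$ with $0<i<J$, these images are disjoint when $n$ is large. For large $J$ this contradicts (G4). ∎

*Proof of Proposition 1.* (a) For small $|t|$ we have $\Pi(t)\le Ct^2$ on maximal components, by Lemma 2(c), and $\Pi(t)\le-c$ on the others. A path from $v_*$ consists of boundedly many edges and of pieces in distinct components, of which at most one is maximal. Using (G2) and summing over the lengths of the non-maximal pieces, we get
$$\sum_{\omega\text{ from }v_*,\ |\omega|=n}w(\omega)e^{th[\omega]}\le Ce^{Ct^2n}.$$
Taking $t=\pm c/\sqrt n$ gives $\sum w(\omega)h[\omega]^8\le Cn^4$. Finally $\ell(\omega)\le C+C\sum_h|h[\omega]|$, where $h$ runs through a basis of $\operatorname{Hom}(H_0,\mathbb R)$.

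(b) By the Lie–Kolchin theorem we can choose $H_0$ such that $\phi(H_0)$ is triangular over $\mathbb C$. If all diagonal entries had modulus one, they would be roots of unity of bounded order by Kronecker's theorem, and $Q$ would be virtually unipotent. So the logarithm of the modulus of some diagonal entry is a homomorphism $h\ne0$. Every path satisfies $\|\phi(\omega)\|\ge ce^{h[\omega]}$.

On a maximal component the central limit theorem for $h$ has mean zero by Lemma 2(c). Its variance is positive, because $h^v$ cannot vanish on the finite index subgroup of Lemma 2(b). Hence $h[\omega_1\cdots\omega_L]\ge\sqrt L$ with $m$-probability at least $c$.

(c) This is a Kesten-type estimate for Gibbs measures (compare [St]), and we prove the form we need. By the Tits alternative [Ti], $Q$ is non-amenable. Fix a maximal component, a vertex $v$ in it, and a loop $\eta$ at $v$ of length $p$.

For multiples $l$ of $p$, let $Q_l$ be generated by the elements $\phi(\xi^{-1}\xi')$, where $\xi,\xi'$ are loops at $v$ of length $l$. Attaching $\eta$ in front or behind shows that $Q_l$ and $\phi(\eta)^{-1}Q_l\phi(\eta)$ both lie in $Q_{l+p}$.

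Suppose all $Q_l$ were amenable. Then so would be their union $Q_\infty$, the increasing union $\bigcup_k\phi(\eta)^kQ_\infty\phi(\eta)^{-k}$, and the cyclic extension of the latter by $\phi(\eta)$. This last group contains the images of all loops at $v$ of length divisible by $p$. By Lemma 2(b) it has finite index in $Q$, a contradiction. So we may fix $l$ with $Q_l$ non-amenable.

Let $k>2l$ be a large constant and $J=\lfloor L/k\rfloor$. For a path of length $L$ in the component, consider the time windows $[ik,ik+l]$ with $0\le i<J$. Call a window *good* if the path is at $v$ at both of its ends. Under $m$ this has a probability $\kappa>0$ that does not depend on $k$. Hence the paths with at least $\kappa J/2$ good windows have weight at least $c$.

Group these paths into classes that have the same good windows and agree outside them. Within a class, each good window can be filled with any loop at $v$ of length $l$. Replace $w(\omega)$ by the comparable weight $W(\omega)$, the exponential of the $L$-th Birkhoff sum of $\theta$, computed with an infinite continuation that depends only on the endpoint.

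Refilling one window changes $\log W$ by a bounded amount. As $\theta$ is Hölder, this amount depends on the fillings of the other windows only up to $O(e^{-\beta k/2})$. So on each class the normalized weight $W$ is at most $\exp(CJe^{-\beta k/2})$ times a product measure on the fillings. Each factor of this product gives mass at least $c$ to every loop. These constants do not depend on $k$.

Since $Q_l$ is non-amenable, Kesten's theorem shows that the image of each factor acts on $\ell^2(Q)$ with norm at most $1-c$. Therefore, within each class and for each $g\in Q$, the normalized weight of $\{\phi(\omega)=g\}$ is at most
$$\exp(CJe^{-\beta k/2})\,(1-c)^{\kappa J/2}.$$
For $k$ fixed large enough this is at most $e^{-c'L}$, with $c'>0$ and $L$ large. There are only $O(e^{\varepsilon d^2L})$ integer matrices of norm at most $e^{\varepsilon L}$. Choosing $\varepsilon<c'/d^2$ completes the proof. ∎

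## 4. Upper Bounds

We follow the route from pseudo-Poincaré to Nash inequalities [CS], but for the quadratic form
$$\mathcal E(\psi)=\langle(\rho-P)\psi,\psi\rangle .$$
All functions $\psi$ on $\Gamma$ are real and finitely supported. Write $\psi(\gamma)=G(\bar\gamma)f(\gamma)$. Since $G*\bar\mu=\rho(G-\delta_e)$, expanding the square gives the ground state identity
$$\mathcal E(\psi)=\frac12\sum_{\gamma,s}\mu(s)G(\bar\gamma)G(\bar\gamma\bar s)\big(f(\gamma s)-f(\gamma)\big)^2+\rho\,G(e)\sum_{\gamma\in N}f(\gamma)^2.\tag{4.1}$$

Fix a finite symmetric generating set $\mathcal A\ni e$ of $N$, and put
$$D(x)=\sum_{\bar\gamma=x}\ \sum_{s\in\Sigma\cup\mathcal A}\big(f(\gamma s)-f(\gamma)\big)^2 .$$
Writing the elements of $\mathcal A$ as words in $\Sigma$, we obtain from (4.1)
$$\sum_xw(x)D(x)\le C\mathcal E(\psi).\tag{4.2}$$
For $b\in N$ let $R_b\psi(\gamma)=\psi(\gamma b)$. Then $\|\psi-R_b\psi\|^2=\sum_\gamma w(\bar\gamma)(f(\gamma b)-f(\gamma))^2$.

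**Lemma 3.** *Let $\sigma$ be a probability measure on $N$ with all atoms at most $1/V$. Suppose that $\sum_b\sigma(b)\|\psi-R_b\psi\|^2\le CL^2\mathcal E(\psi)$ for all $\psi$. Then*
$$r_{2n}\le e^{-cn/L^2}+2/V .$$

*Proof.* Put $R_\sigma=\sum\sigma(b)R_b$ and $\bar\psi(x)=\sum_{\bar\gamma=x}|\psi(\gamma)|$. On the fibre over $x$, the function $R_\sigma\psi$ has $\ell^1$-norm at most $\bar\psi(x)$ and supremum at most $\bar\psi(x)/V$. Hence
$$\|\psi\|^2\le2\|\psi-R_\sigma\psi\|^2+2\|R_\sigma\psi\|^2\le CL^2\mathcal E(\psi)+2\|\bar\psi\|^2/V .$$
For $\psi=\rho^{-n}\mu^{*n}$ we have $\|\psi\|^2=r_{2n}$, $\|\bar\psi\|\le1$ and $\mathcal E(\psi)\le r_{2n}-r_{2n+2}$. It follows that
$$r_{2n+2}-2/V\le\Big(1-\frac1{CL^2}\Big)(r_{2n}-2/V),$$
and we iterate. ∎

Choose a lift in $\Sigma$ of each element of $\bar\Sigma$. For $y\in\mathbb S_L$ let $\hat y_j\in\Gamma$ be the product of the lifts of the first $j$ letters of the geodesic to $y$. Define
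$$X(y)=\Big\{\prod_{j=1}^L\hat y_ja_j\hat y_j^{-1}:\ a_1,\dots,a_L\in\mathcal A\Big\}\subset N .$$
These elements can be exponentially long in $N$. The next lemma shows that on average they cost no more than elements of length $L$.

**Lemma 4.** *For every choice of elements $b(y)\in X(y)$,*
$$\sum_{y\in\mathbb S_L}w(y)\|\psi-R_{b(y)}\psi\|^2\le CL^2\mathcal E(\psi).$$

*Proof.* Let $s_1,\dots,s_L$ be the lifted letters and $b=b(y)$. Then $s_1a_1\cdots s_La_L=b\hat y_L$. So $\gamma$ and $\gamma b$ are both joined to $\gamma b\hat y_L$, by the paths with steps $s_1,a_1,\dots,s_L,a_L$ and $s_1,\dots,s_L$ respectively.

Together these paths have $3L$ steps. At most three of the steps start in the fibre over each point $\bar\gamma y_j$. Right multiplication maps fibres bijectively to fibres, so the Cauchy–Schwarz inequality gives
$$\sum_{\bar\gamma=x}\big(f(\gamma b)-f(\gamma)\big)^2\le9L\sum_{j=0}^LD(xy_j).$$
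Multiply by $w(x)w(y)$ and sum over $x$ and $y$. By (3.1) and (3.2) the result is at most
$$CL\sum_x\sum_{|g|\le L}w(x)w(g)D(xg)\le CL^2\sum_zw(z)D(z).$$
Now apply (4.2). ∎

**Lemma 5.** *If $N$ is nilpotent, then $|X(y)|\ge c\|\phi(y)\|^c$.*

*Proof.* The image of $X(y)$ in $\mathbb Z^d$ consists of the sums $\sum_j\phi(y_j)a_j$. Put $m_j=\max_{a\in\mathcal A}|\phi(y_j)a|$. Then $m_j\asymp\|\phi(y_j)\|$, and $m_{j+1}\le Km_j$ for a constant $K\ge1$.

For $i\ge1$ let $j_i$ be the first index with $m_j\ge(2K)^im_0$, as long as there is one. Then $m_{j_{i+1}}>2m_{j_i}$. So vectors $\phi(y_{j_i})a$ that attain these maxima have distinct subset sums. Their number is at least $\log(m_L/m_0)/\log(2K)-1$. ∎

### 4.1. Proof of the upper bounds in Theorem 1

In case (i) we use $p_n\le\bar\mu^{*n}(e)$ and (G1).

Suppose that $N$ has exponential growth. By (4.2) and the triangle inequality, $\|\psi-R_b\psi\|^2\le CL^2\mathcal E(\psi)$ for all $b\in\mathcal A^L$. So Lemma 3 applies to the uniform measure on $\mathcal A^L$, with $V=e^{cL}$.

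Otherwise let $E\subset\mathbb S_L$ be the set from Proposition 1(b) or (c). Let $\sigma$ be the mixture of the uniform measures on the sets $X(y)$, $y\in E$, with coefficients $w(y)/w(E)$. Averaging Lemma 4 over the choices of $b(y)$ verifies the hypothesis of Lemma 3. By Lemma 5 we may take $V=ce^{c\sqrt L}$ in case (ii) and $V=ce^{cL}$ in case (iii).

We choose $L\asymp n^{2/5}$ in case (ii) and $L\asymp n^{1/3}$ in case (iii). Odd indices follow by monotonicity. ∎

## 5. Lower Bounds

We construct a function that is almost an eigenfunction for $\rho$ and has small support in each fibre. This adapts the method of Følner couples [CGP]. In case (ii) the support in $H$ is too large for the usual volume argument. We avoid paying for it by means of the rapid decay property, whose use for return probabilities comes from [CPS].

**Lemma 6.** *Let $0\ne\psi\ge0$ be supported over the ball of radius $L$ in $H$, with at most $V$ points of support in each fibre. If $\mathcal E(\psi)\le CL^{-2}\|\psi\|^2$ and $L$ is large, then*
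$$r_{2n}\ge L^{-C}V^{-1}e^{-Cn/L^2}.$$

*Proof.* Let $\lambda$ denote the left regular representation. By Jensen's inequality,
$$\rho^{2n}e^{-Cn/L^2}\|\psi\|^2\le\langle P^{2n}\psi,\psi\rangle=\|\psi*\mu^{*n}\|^2\le\|\lambda_\Gamma(\psi)\|^2\,p_{2n}.$$
Let $\psi^*(\gamma)=\psi(\gamma^{-1})$. Since $\psi\ge0$, the value at $e$ of each convolution power of $\psi^**\psi$ can only increase under projection to $H$. Hence $\|\lambda_\Gamma(\psi)\|\le\|\lambda_H(\bar\psi)\|$.

Hyperbolic groups have the rapid decay property [Jo, Ha], which says that $\|\lambda_H(\bar\psi)\|\le L^C\|\bar\psi\|$. Finally $\|\bar\psi\|^2\le V\|\psi\|^2$. ∎

### 5.1. Coalescing tracks

Geodesics to neighbouring points stay close but need not merge. We repair this by randomizing them, which is a probabilistic form of Mineyev's construction [Mi].

A *track* to $x$ is a sequence $\mathbf z=(z_j)_{j\in\mathbb Z}$ in $H$ with $d(z_j,x_j)\le12\delta$ for all $j$, with $z_j=e$ for $j\le0$, and with $z_j=x$ for $j\ge|x|$.

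**Lemma 7.** *For each $x$ there is a random track $\mathbf z^x$ to $x$ with the following property. If $d(x,x')\le1$, then $\mathbf z^x$ and $\mathbf z^{x'}$ can be coupled so that they agree for $j\le|x|-T$, where $T\ge0$ and $\mathbb P(T>t)\le Ce^{-ct}$.*

*Proof.* Let $K=10\delta$. For $|y|\ge kK$, let $\mathcal F_k(y)$ be the set of points of $\mathbb S_{kK}$ within $\delta$ of $y_{kK}$. Put $m=\max(0,\lfloor|x|/K\rfloor-1)$. Choose $Z_m$ uniformly in $\mathcal F_m(x)$, and then $Z_k$ uniformly in $\mathcal F_k(Z_{k+1})$ for $k=m-1,\dots,0$. Set $z_j=Z_{\lfloor j/K\rfloor}$ for $0\le j\le mK$, and $z_j=x_j$ otherwise.

Suppose that $y\in\mathbb S_{(k+1)K}$ is within $3\delta$ of $x_{(k+1)K}$. Their Gromov product is then at least $kK$, so $x_{kK}\in\mathcal F_k(y)$. By induction $d(Z_k,x_{kK})\le2\delta$, and we have defined a track.

At every level used by both chains, the chain for $x'$ is within $3\delta$ of the geodesic to $x$. Run the two chains independently until they meet, and together afterwards. At each step both jump to $x_{kK}$ with probability at least $c$. ∎

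From now on $L=2^I$ is large and $|x|\le L$. The next lemma confines a track to a region of width $\sqrt L$, by a cut-off that changes only by about $1/L$ per step. This is the source of the exponent $1/5$. The cut-off uses a discrete Sobolev norm, in the spirit of Garsia, Rodemich and Rumsey [GRR].

**Lemma 8.** *Let $\ell$ be as in Proposition 1(a). There is a function $F$ on tracks, with values in $[0,1]$, such that:*

(a) *if $F(\mathbf z)>0$, then $\ell(z_j)\le C\sqrt L$ for all $j$;*

(b) *$\sum_{x\in\mathbb S_n}w(x)\,\mathbb EF(\mathbf z^x)^2\ge c$ for $n\le L$;*

(c) *for $s\in\bar\Sigma$ and $n\le L$, under the coupling of Lemma 7,*
$$\sum_{x\in\mathbb S_n,\ |xs|\le L}w(x)\,\mathbb E\big(F(\mathbf z^x)-F(\mathbf z^{xs})\big)^2\le CL^{-2}.$$

*Proof.* For a track $\mathbf z$ to $x$ put $h_j=\ell(z_j)$ and
$$a_j(\mathbf z)=L^{-3}\sum_{i=0}^I(L/2^i)^{3/2}|h_j-h_{j-2^i}|^4,\qquad U=\sum_{j=1}^{|x|}a_j .$$
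Define $F=(1-U/A)_+$, where $A$ is a large constant.

(a) Suppose that $U\le A$ and $1\le j\le|x|$. Let $M_i$ be the average of $h_l$ over $j-2^i<l\le j$. Then $2(M_i-M_{i+1})$ is the average of $h_l-h_{l-2^i}$ over the same range. Hölder's inequality gives
$$|M_i-M_{i+1}|\le\big(2^{-i}AL^3(2^i/L)^{3/2}\big)^{1/4}=A^{1/4}\sqrt L\,(2^i/L)^{1/8}.$$
Since $h_{l-L}=0$ for $l\le L$, the same bound with $i=I$ holds for $|M_I|$. Summing over $i$ bounds $h_j=M_0$.

(b) For every track to $x$ or to a neighbour of $x$ we have $a_j\le Ca_j^*(x)$, where
$$a_j^*(x)=L^{-3}\sum_{i=0}^I(L/2^i)^{3/2}\big(1+\ell(x_{j-2^i}^{-1}x_j)\big)^4 .$$
By Minkowski's inequality, (3.1) and Proposition 1(a),
$$\Big(\sum_{x\in\mathbb S_n}w(x)a_j^*(x)^2\Big)^{1/2}\le CL^{-3}\sum_{i=0}^I(L/2^i)^{3/2}4^i\le\frac CL.\tag{5.1}$$
Hence $\sum_{x\in\mathbb S_n}w(x)\,\mathbb EU\le C$. Since $F^2\ge1-2U/A$ and $w(\mathbb S_n)\ge c$, statement (b) holds for large $A$.

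(c) The term $a_j$ depends only on the track up to time $j$. So the two values of $U$ differ by at most $C\sum_{n-T<j\le n+1}a_j^*(x)$. By the tail bound for $T$, the second moment of this sum is at most $C\sum_{t\ge0}e^{-ct}a^*_{n+1-t}(x)^2$. Now apply (5.1). ∎

### 5.2. The fibres

In cases (i) and (ii) let $\mathfrak n$ be the Lie algebra of the Mal'cev completion of $N$, and let $\operatorname{Ad}$ be the action of $\Gamma$ on it. An automorphism of $\mathfrak n$ that is unipotent on the abelianization is unipotent. Hence $\operatorname{Ad}\Gamma$ is virtually solvable, and in case (i) it is virtually unipotent.

Let $\Gamma_0$ be the preimage of the identity component of the Zariski closure of $\operatorname{Ad}\Gamma$. It contains $N$, because $\operatorname{Ad}N$ is unipotent, and it acts by triangular matrices over $\mathbb C$. The diagonal entries are characters of $H_0=\Gamma_0/N$. In case (i) they have modulus one.

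In case (ii) we take $F$ from Lemma 8 for this $H_0$. In cases (i) and (iii) we take $F=1$, which satisfies (b) and (c) of that lemma.

Fix a lift $g^\circ\in\Gamma$ of each $g\in H$, with $e^\circ=e$. For a track put $u_j=(z_{j-1}^{-1}z_j)^\circ$ and $\tilde z_j=u_1\cdots u_j$. The elements $u_j$ lie in a fixed finite set.

Let $\mathbf z,\mathbf z'$ be tracks to $x$ and $x\bar s$, where $s\in\Sigma$ and both endpoints have length at most $L$. Put $g_j=(z_j^{-1}z_j')^\circ$ and $b_j=\tilde z_jg_j\tilde z_j'^{-1}\in N$. Then $b_0=e$ and
$$b_{j+1}=\tilde z_j\big(u_{j+1}g_{j+1}u_{j+1}'^{-1}g_j^{-1}\big)\tilde z_j^{-1}\,b_j,\qquad \tilde z_Ls\tilde z_L'^{-1}=\tilde z_L\big(sg_L^{-1}\big)\tilde z_L^{-1}\,b_L.\tag{5.2}$$
The bracketed elements lie in a fixed finite set $\mathcal R\subset N$, which we take to contain $e$. Define
$$\Omega=\{\tilde z_jr\tilde z_j^{-1}:\ r\in\mathcal R,\ 0\le j\le L,\ F(\mathbf z)>0\}.$$
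If $F(\mathbf z)>0$, then (5.2) has two consequences.

- **(T1)** If the tracks agree for $j\le|x|-T$, then $\tilde z_Ls\tilde z_L'^{-1}\in\Omega^{T+2}$.
- **(T2)** If $\mathbf z'$ is the fixed geodesic to $x$, then $\tilde z_L\tilde z_L'^{-1}\in\Omega^L$.

**Lemma 9.** *There is a finitely supported function $\Phi\ge0$ on $N$, not identically zero, such that*
$$\|\Phi(\cdot\,b)-\Phi\|\le CL^{-1}\|\Phi\|\quad(b\in\Omega),\qquad|\operatorname{supp}\Phi\cdot\Omega^L|\le V .$$
*Here $V=L^C$, $e^{C\sqrt L}$ and $e^{CL}$ in cases* (i), (ii) *and* (iii) *respectively.*

*Proof.* First let $N$ be nilpotent, and put $R=1+\max_{b\in\Omega}|b|_N$. Define $\Phi(a)=(1-|a|_N/(RL))_+$. Then $|\Phi(ab)-\Phi(a)|\le1/L$ for $b\in\Omega$, and the difference is non-zero on at most $2|\operatorname{supp}\Phi|$ points. Balls of radius $t$ in $N$ have size $\asymp t^D$ for some $D$ (see [VSC]). Hence $|\operatorname{supp}\Phi|\le C\|\Phi\|^2$, and the lemma holds with $V=C(RL)^D$.

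Since $|a|_N\le C(1+\|\log a\|)$, it remains to bound $\|\operatorname{Ad}\tilde z_j\|$. The bound $e^{CL}$ always holds, and this settles case (iii) for nilpotent $N$.

In the other two cases, insert representatives $t_i$ of the cosets of $\tilde z_i$ modulo $\Gamma_0$, with $t_0=e$. Up to the bounded factor $\operatorname{Ad}t_j$, the matrix $\operatorname{Ad}\tilde z_j$ is the product of the triangular matrices $\operatorname{Ad}(t_{i-1}u_it_i^{-1})$, which come from a finite set.

Each entry of this product is a sum of at most $L^C$ terms. Each term is a product of boundedly many off-diagonal entries and boundedly many runs of consecutive diagonal entries. In case (i) a run has modulus one. In case (ii) a run from $i$ to $i'$ has modulus at most $\exp(C(1+\ell(z_i)+\ell(z_{i'})))$, which is at most $e^{C\sqrt L}$ by Lemma 8(a). This gives the stated values of $V$.

Now let $N$ have exponential growth. Let $M$ be its largest nilpotent normal subgroup. Then $M$ is normal in $\Gamma$ and $Y=N/M$ is abelian.

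We claim that $\Gamma$ acts on $Y$ through a finite group. For $\gamma\in\Gamma$ the group $\langle N,\gamma\rangle$ is polycyclic. So it has a normal subgroup $K$ of finite index with $[K,K]$ nilpotent, and $[K,K]\subset M$. Thus a power of $\gamma$ acts trivially on a subgroup of finite index in $Y$. The claim follows because torsion subgroups of $GL_r(\mathbb Z)$ are finite.

Choose a section $t:Y\to N$ with $|t(q)|_N\le C|q|$. By the claim, the images $q_b\in Y$ of the elements $b\in\Omega$ lie in a fixed finite $\Gamma$-invariant set. For $q$ in this set, conjugating $m\,t(q)$ by a generator of $\Gamma$ multiplies $1+|m|_M$ by at most a constant. Hence $b=m_b\,t(q_b)$ with $|m_b|_M\le e^{CL}$.

Let $C_1=1+\max|q_b|$ and $|q|\le C_1L$. We have
$$t(q)\,b=\big[t(q)m_bt(q)^{-1}\big]\big[t(q)t(q_b)t(q+q_b)^{-1}\big]\,t(q+q_b).$$
The first bracket has $M$-length at most $e^{CL}$. The second is a word of length $O(L)$ that is trivial in the abelian group $Y$. It is therefore a product of $O(L^2)$ conjugates of elements of a fixed finite subset of $M$, by words of length $O(L)$. So the two brackets together have $M$-length at most some $R=e^{CL}$.

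Define
$$\Phi(m\,t(q))=(1-|q|/L)_+\,\big(1-|m|_M/(RL)\big)_+ .$$
In the range $|q|\le C_1L$, right multiplication by $b\in\Omega$ changes $q$ by $O(1)$ and multiplies $m$ on the right by an element of length at most $R$. Thus $|\Phi(ab)-\Phi(a)|\le C/L$. Polynomial growth of $Y$ and $M$ again gives $|\operatorname{supp}\Phi|\le C\|\Phi\|^2$. Finally, $\operatorname{supp}\Phi\cdot\Omega^L$ lies in $\{|q|\le C_1L,\ |m|_M\le2RL\}$, a set of size at most $e^{CL}$. ∎

### 5.3. Proof of the lower bounds in Theorem 1

Let $\chi(t)=\max(0,\min(t,1-t))$. For $\gamma$ in the fibre over $x$ with $|x|\le L$, and with $\mathbf z=\mathbf z^x$, define
$$f(\gamma)=\chi(|x|/L)\,\Big(\mathbb E\big[F(\mathbf z)^2\,\Phi(\gamma\tilde z_L^{-1})^2\big]\Big)^{1/2}.$$
Put $f=0$ elsewhere, and let $\psi(\gamma)=G(\bar\gamma)f(\gamma)$. By (T2) and Lemma 9, each fibre contains at most $V$ points of the support of $\psi$. By Lemma 8(b),
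$$\|\psi\|^2=\|\Phi\|^2\sum_{|x|\le L}w(x)\,\chi(|x|/L)^2\,\mathbb EF(\mathbf z^x)^2\ge cL\|\Phi\|^2 .$$

Let $s\in\Sigma$ and $x'=x\bar s$. If $|x|>L$ or $|x'|>L$, then $f$ vanishes on both fibres. Otherwise couple $\mathbf z=\mathbf z^x$ and $\mathbf z'=\mathbf z^{x'}$ as in Lemma 7. We have
$$\gamma s\tilde z_L'^{-1}=(\gamma\tilde z_L^{-1})\,b,\qquad b=\tilde z_Ls\tilde z_L'^{-1}.$$
On the event $F(\mathbf z)>0$, (T1) and Lemma 9 give $\|\Phi(\cdot\,b)-\Phi\|\le C(T+2)L^{-1}\|\Phi\|$.

Write $\chi,F,\Phi$ and $\chi',F',\Phi'$ for the three factors at $\gamma$ and at $\gamma s$. Then
$$\chi'F'\Phi'-\chi F\Phi=(\chi'F'-\chi F)\,\Phi'+\chi F\,(\Phi'-\Phi).$$
The triangle inequality in $L^2(\mathbb P)$, together with $|\chi'-\chi|\le1/L$ and $\mathbb ET^2\le C$, yields
$$\sum_{\bar\gamma=x}\big(f(\gamma s)-f(\gamma)\big)^2\le C\|\Phi\|^2\Big(L^{-2}+\mathbb E\big(F(\mathbf z)-F(\mathbf z')\big)^2\Big).$$

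The function $f$ vanishes on $N$. Hence (4.1), (G4) and Lemma 8(c) give
$$\mathcal E(\psi)\le CL^{-1}\|\Phi\|^2\le CL^{-2}\|\psi\|^2 .$$
By Lemma 6, $r_{2n}\ge L^{-C}V^{-1}e^{-Cn/L^2}$. We take for $L$ a power of two of order $n^{1/2}$, $n^{2/5}$ and $n^{1/3}$ in cases (i), (ii) and (iii) respectively. Since $r_n$ is non-increasing, this completes the proof of Theorem 1. ∎

## 6. Examples

**Example 3** (Example 1 continued). Consider simple random walk on $\Gamma_{A,B}$ for the eight standard generators. It projects to a lazy simple random walk on $F_2$, so for all $A$ and $B$
$$\rho=\frac12+\frac{\sqrt3}4,\qquad w(x)=w(e)\,3^{-|x|}.$$
A typical geodesic is thus a non-backtracking random walk. The correction depends on the matrices as follows.

| $A$ | $B$ | $r_n$ |
|---|---|---|
| $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ | identity | polynomial |
| $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ | identity | $\exp(-\Theta(n^{1/5}))$ |
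| $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ | $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ | $\exp(-\Theta(n^{1/3}))$ |

In the second line $\phi(y)=A^{h(y)}$, where $h$ is the exponent sum of the first generator. Along a typical geodesic of length $L$ it has order $\sqrt L$.

**Example 4** (Example 2 continued). Let $\Gamma$ be the fundamental group of a $2$-torus bundle over a closed negatively curved manifold, with monodromy group $Q\subset SL_2(\mathbb Z)$. We are in case (i) if $Q$ contains no hyperbolic matrix. We are in case (ii) if $Q$ is virtually cyclic and contains one, and in case (iii) otherwise.

For $SL_2(\mathbb Z)\ltimes\mathbb Z^2$ the quotient is virtually free and $Q=SL_2(\mathbb Z)$. Hence every symmetric measure with finite generating support satisfies
$$p_{2n}=\rho^{2n}\exp\big(-\Theta(n^{1/3})\big).$$
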